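\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}

\title[Weakly integrable almost complex structures]
{Weakly integrable almost complex structures and failure of the
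Newlander--Nirenberg theorem in $C^0\cap W^{1,1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that every almost complex structure on a closed manifold of real
dimension at least four is a uniform limit of continuous almost complex
structures of class $W^{1,1}\cap H^{1/2}$ whose Nijenhuis tensor vanishes
almost everywhere.  These structures have no nonconstant holomorphic
function on any open set.  Thus the Newlander--Nirenberg theorem fails in
$C^0\cap W^{1,1}$, and its integrability condition satisfies an
$h$-principle in this class in every dimension.  The Sobolev exponent in
the approximation is sharp: for $p>1$, a smooth uniform limit of continuous
$W^{1,p}$ structures with vanishing Nijenhuis tensor is integrable.  The
construction is a convex integration scheme with intermittent profiles
supported near Cantor sets.
\end{abstract}

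\keywords{Almost complex structures, Newlander--Nirenberg theorem,
Nijenhuis tensor, convex integration, intermittency, $h$-principle}
\subjclass[2020]{32Q60, 53C15, 35D30}

\maketitle

\section{Introduction}

\subsection{The Nijenhuis equation}

Let $M$ be a closed smooth manifold of real dimension $2n$, with $n\geq2$.
An almost complex structure is a field $J$ of endomorphisms of $TM$ with
$J^2=-I$.  We study the equation $N_J=0$, where
\begin{equation}\label{eq:Nijenhuis}
 N_J(X,Y)=[JX,JY]-J[JX,Y]-J[X,JY]-[X,Y]
\end{equation}
is the Nijenhuis tensor.  In a chart, $N_J=\cB(J,J)$, where for matrix
fields $K,W$ and constant vectors $X,Y$
\begin{equation}\label{eq:bilinear}
 \cB(K,W)(X,Y)=(\partial_{KX}W)Y-(\partial_{KY}W)X
 +K(\partial_YW)X-K(\partial_XW)Y.
\end{equation}
This expression is bilinear in $K$ and $\nabla W$.  Hence $N_J$ is an
$L^1$ function for $J\in C^0\cap W^{1,1}$, and it depends continuously on
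$J$ in this space.  At almost every point $(J,\nabla J)$ is the first jet
of a smooth almost complex structure, so $N_J$ is independent of the chart.
The expression \eqref{eq:bilinear} is also a well-defined distribution for
$J\in H^{1/2}$.

\subsection{Integrability theory and existence of complex structures}

Newlander and Nirenberg proved that a smooth $J$ with $N_J=0$ has
holomorphic coordinates near every point~\cite{NN}.  The regularity
required of $J$ was lowered in work of Nijenhuis--Woolf~\cite{NW},
Malgrange~\cite{Malgrange}, and Webster~\cite{Webster}; see
Street~\cite{Street} for sharp regularity of the coordinates.  The closest
earlier result is due to Hill--Taylor~\cite{HT}, who went below Lipschitz
regularity.  Their theorem covers $J\in C^\alpha$ for $\alpha>1/2$ and
$J\in W^{1,p}$ for $p>2n$.  In real dimension two, bounded measurable
coefficients suffice~\cite{AB}.

For $n\geq2$, these results leave open whether the theorem holds for all
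continuous structures for which $N_J$ is defined.  Without continuity there
is an elementary counterexample.  The pullback of the standard structure of
$\C^n$ by $x\mapsto x/\abs x^2$ is bounded and belongs to
$W^{1,p}_{\mathrm{loc}}$ for $p<2n$, and by Hartogs' theorem it has no
chart at the origin.  We know of no earlier continuous counterexample.

A second question is which almost complex manifolds carry a solution of
$N_J=0$.  There are closed almost complex four-manifolds with no complex
structure~\cite{VdV}.  Yau asked whether every closed almost complex
manifold of real dimension at least six has one~\cite[Problem~52]{Yau}.
On open manifolds of small homotopy dimension, existence follows from work
of Gromov and Landweber~\cite{Gromov,Landweber}.  On certain closed
manifolds, Evans~\cite{Evans} and Fernandez--Shin--Wilson~\cite{FSW}
constructed families of structures with small Nijenhuis tensor.  These
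families do not provide a solution in the limit.

We answer the first question negatively.  We answer the second one for weak
solutions, in every dimension and homotopy class, and we find the Sobolev
exponent at which approximation by weak solutions ceases to be possible.

\subsection{Main results}

Fix a Riemannian metric on $M$.  Norms involving derivatives are computed
in a fixed finite atlas.

\begin{definition}[Weakly integrable structure]
Let $1\leq p<\infty$.  An almost complex structure $J$ is weakly integrable
of class $W^{1,p}$ if $J\in C^0\cap W^{1,p}$ and $N_J=0$ almost everywhere.
\end{definition}

\begin{definition}[Holomorphic function]
Let $J$ be continuous and let $U\subset M$ be open.  A function
$F\in W^{1,2}_{\mathrm{loc}}(U;\C)$ is $J$-holomorphic if
$dF\circ J=i\,dF$ almost everywhere.
\end{definition}

\begin{theorem}[Flexibility in $W^{1,1}$]\label{thm:flex}
Let $J_0$ be a continuous almost complex structure on a closed manifold $M$
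of real dimension $2n\geq4$, and let $\eps>0$.  There is an almost complex
structure $J$ on $M$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
 \item $J$ is weakly integrable of class $W^{1,1}$, and
 $\norm{J-J_0}_{L^\infty}<\eps$.
 \item $J\in H^{1/2}$, and $J$ has modulus of continuity $C/\abs{\log r}$
 for small $r$.
 \item Every $J$-holomorphic function on a connected open subset of $M$ is
 constant.
\end{enumerate}
\end{theorem}

For small $\eps$, the structure $J$ is homotopic to $J_0$.  The theorem
applies in particular to $S^6$ and to the almost complex four-manifolds
that have no complex structure.  By (iii), $J$ has no holomorphic chart at
any point.  For the same reason, the theorem does not decide Yau's problem
for smooth structures.

\begin{theorem}[Rigidity above $W^{1,1}$]\label{thm:rigid}
For each $k$, let $J_k$ be weakly integrable of class $W^{1,p_k}$ for some
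$p_k>1$.  If $J_k$ converges uniformly to a smooth almost complex structure
$J$, then $N_J=0$.
\end{theorem}

No uniform Sobolev bound is assumed in Theorem~\ref{thm:rigid}.  Together,
the two theorems show that a smooth almost complex structure is a uniform
limit of weakly integrable structures of class $W^{1,p}$ if and only if
$p=1$ or it is itself integrable.

\subsection{Cantor profiles and transverse contraction}

Intermittent profiles appear in Radu's construction of singular solutions of the KP
and modified KP equations~\cite{Radu}, which builds on~\cite{GMPR,ABGN} and
on intermittent convex integration~\cite{BV}.  There a smooth error is
cancelled by a periodic profile that is concentrated in a small part of
each period cell and has one exactly normalized moment.  The increment is
small in low $L^p$ norms, and the oscillation left by the profile is small
in a negative norm.  Since the errors tend to zero only in that norm, the
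nonlinearity in~\cite{Radu} is defined by a Fourier series.

The first half of our step uses a similar profile.  Locally $N_J$ is a sum of
tensors $T=\overline{dz_1\wedge dz_2}\,v$.  A small perturbation of $J$
replaces $T$ by $\nu T$, where $\nu(z_1,z_2)$ is a concentrated periodic
density of mean one.  Like a Mikado flow~\cite{DS}, the profile is constant
in the remaining variables.  Moving an error onto a small set is also the
mechanism in~\cite{KN}.  This operation does not decrease the $L^1$ norm of
the error.

The second half uses the diffeomorphism invariance of the equation to
obtain decay in $L^1$.  We push the structure forward by a map whose
derivative on $\supp\nu$ is
\[
 (z_1,z_2,z_3,\ldots,z_n)\longmapsto
 (\kappa z_1,\kappa z_2,z_3,\ldots,z_n).
\]
This linear map commutes with $i$.  It multiplies volume by $\kappa^4$ and
the size of a $(1,2)$-tensor by at most $\kappa^{-2}$.  The concentrated
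error therefore gains a factor $\kappa^2$ in $L^1$.

To keep $J$ continuous, the contraction must be spread over many scales.
We place $\nu$ on the last generation of a finite Cantor construction of
dimension three in $\R^4$ and contract each generation slightly.  Nested
radial maps of this type are classical in quasiconformal
theory~\cite{GV}.  The fact that small radial distortions can accumulate
also underlies the pathological solutions in~\cite{JMV}.  Dimension three
is the value at which every generation contributes equally both to the
potential of $\nu$ and to the $W^{2,1}$ norm of the map.

With about $\log\la$ generations, one step changes $J$ by $O(1/\log\la)$
uniformly and by $O((\log\la)^3\norm T_{L^1})$ in $W^{1,1}$.  The next
frequency is a fixed power of $\la$, independent of $\kappa$.  The
logarithmic losses thus grow at a fixed geometric rate, which the gain
overcomes when $\kappa$ is small.

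\section{Tensor identities and intermittent profiles}

\subsection{Frames and elementary tensors}

A continuous almost complex structure can be approximated uniformly by
smooth ones, so we assume that $J_0$ is smooth.  Cover $M$ by finitely many
charts $U_a$ carrying smooth $J_0$-complex frames $e_1,\ldots,e_n$.  We
assume that the charts and frames extend to a neighborhood of
$\overline{U_a}$, and we omit the index $a$ on the frames.  Let
$\psi_a\in C_c^\infty(U_a)$ be a partition of unity.

Choose $\eps_0\in(0,1)$ so small that, whenever
$\norm{J-J_0}_{L^\infty}\leq\eps_0$, the frames are uniformly nondegenerate
complex frames for $J$.  The dual $J$-complex-linear forms
$\alpha_1^J,\ldots,\alpha_n^J$ are then smooth functions of $(x,J(x))$ with
bounded derivatives.

Constants denoted by $C$, or implicit in $\lesssim$, depend only on these
fixed data.  A subscript $\kappa$ indicates additional dependence on the
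parameter $\kappa\in(0,1/2)$.

For an index $b=(a,j,l)$ with $j<l$ and a vector field $v$ supported in
$\supp\psi_a$, define
\begin{equation*}
 T_b[J,v](X,Y)=\overline{(\alpha_j^J\wedge\alpha_l^J)(X,Y)}\;v,
\end{equation*}
where complex scalars act on $TM$ through $J$.  Let $b_*$ be the number of
indices $b$.  We have the pointwise bounds
\begin{equation}\label{eq:T-Lipschitz}
 \abs{T_b[J,v]}\lesssim\abs v,\qquad
 \abs{T_b[J,v]-T_b[K,v]}\lesssim\abs{J-K}\abs v.
\end{equation}
The tensor $N_J$ is alternating and satisfies $N_J(JX,Y)=-JN_J(X,Y)$.
Therefore
\begin{equation}\label{eq:decomposition}
 N_J=\sum_{b=(a,j,l)}T_b\bigl[J,\psi_aN_J(e_j,e_l)\bigr].
\end{equation}

\subsection{The linearized equation and holomorphic functions}

On $\C^n$ write $z'=(z_1,z_2)$, $\partial_j=\partial/\partial z_j$, and
$\partial_{\bar j}=\partial/\partial\bar z_j$.  We denote the standard
structure by $i$.

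\begin{lemma}\label{lem:linear}
Let $\phi=\phi(z')$ be smooth and real, let $v\in\C^n$, and define the
antilinear matrix field
\[
 SY=(\bar Y_1\,\partial_2\phi-\bar Y_2\,\partial_1\phi)\,v.
\]
Then
\[
 \cB(i,[S,i])=(\Delta\phi)\,\overline{dz_1\wedge dz_2}\;v.
\]
\end{lemma}

\begin{proof}
Let $WY=\sum_l\bar Y_lw_l$ with $w_l:\C^n\to\C^n$.  Since
$\partial_{iX}-i\partial_X=-2i\sum_j\bar X_j\partial_{\bar j}$, formula
\eqref{eq:bilinear} gives
\[
 \cB(i,W)=-2i\sum_{j<l}\overline{dz_j\wedge dz_l}\;
 (\partial_{\bar j}w_l-\partial_{\bar l}w_j).
\]
For $W=[S,i]=-2iS$ we have $w_1=-2i(\partial_2\phi)v$,
$w_2=2i(\partial_1\phi)v$, and $w_l=0$ for $l\geq3$.  These functions depend
only on $z'$, so only $(j,l)=(1,2)$ contributes.  Finally,
$\partial_{\bar1}w_2-\partial_{\bar2}w_1=\frac i2(\Delta\phi)v$.
\end{proof}

\begin{lemma}\label{lem:holomorphic}
Let $J$ be a continuous and $K$ a smooth almost complex structure, with
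$\norm{K-J_0}_{L^\infty}\leq\eps_0$.  Let $F$ be $J$-holomorphic on an open
set $U\subset U_a$.  For every Lipschitz function $\zeta$ with compact
support in $U$,
\begin{multline*}
 \abs{\int\zeta\,dF\bigl(N_K(e_1,e_2)\bigr)}\\
 \lesssim\norm{dF}_{L^2(\supp\zeta)}\norm{J-K}_{L^2}
 \bigl(\norm{\nabla\zeta}_{L^\infty}
 +(1+\norm K_{C^1})\norm\zeta_{L^\infty}\bigr).
\end{multline*}
\end{lemma}

\begin{proof}
Put $\gamma=dF\circ K-i\,dF$.  For any smooth function $F$,
\[
 d\gamma(X,Y)=X(KY)F-Y(KX)F-(K[X,Y])F.
\]
Substituting $(KX,Y)$ and $(X,KY)$ and adding, we obtain from
\eqref{eq:Nijenhuis} that
\[
 dF\bigl(N_K(X,Y)\bigr)=d\gamma(KX,Y)+d\gamma(X,KY).
\]
By approximation, this identity holds in distributions for
$F\in W^{1,2}_{\mathrm{loc}}$.  If $F$ is $J$-holomorphic, then
$\gamma=dF\circ(K-J)$.  Test the identity with $\zeta$, integrate by parts
once, and apply the Cauchy--Schwarz inequality.
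\end{proof}

\subsection{Periodic Cantor profiles}

Let $\T^4=\R^4/\Z^4$.  We identify functions on $\T^4$ with periodic
functions on $\R^4=\C^2$.

\begin{lemma}\label{lem:profile}
Fix $\kappa\in(0,1/2)$.  Let $\la$ be sufficiently large, put $L=\log\la$,
and let $\la^{-6}\leq t\leq\la^{-4}$.  There are smooth functions
$\nu,\varphi,\sigma:\T^4\to\R$ and $V:\T^4\to\R^4$ such that $\nu$ and $V$
vanish outside $B(0,t)+\Z^4$ and
\begin{gather}
 \nu\geq0,\qquad\int_{\T^4}\nu=1,\qquad\Delta\varphi=\nu-1,
 \label{eq:moment}\\
 \norm{\nabla\varphi}_{L^\infty}\lesssim Lt^{-3},\qquad
 \norm{\nabla\varphi}_{L^1}\lesssim1,\qquad
 \norm{\nabla^2\varphi}_{L^1}\lesssim L,
 \label{eq:potential}\\
 0\leq\sigma\leq1-\kappa,\qquad
 \abs{DV-\sigma I}\lesssim_\kappa L^{-1},\qquad
 DV=(1-\kappa)I\ \text{ on }\supp\nu,
 \label{eq:contraction}\\
 \norm V_{L^\infty}\lesssim t,\qquad
 \norm{D^2V}_{L^1}\lesssim_\kappa t^3,\qquad
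 \norm\varphi_{C^3}+\norm V_{C^3}\leq\la^{50}.
 \label{eq:profile-size}
\end{gather}
\end{lemma}

\begin{proof}
For a large integer $\Gamma$, the lattice $4\Gamma^{-1}\Z^4$ has at least
$c\Gamma^4\geq\Gamma^3$ points in $B(0,1/2)$.  Fix such a $\Gamma\geq4$ and
$\Gamma^3$ of these points $y_1,\ldots,y_{\Gamma^3}$.  The balls
$B(y_k,2/\Gamma)$ are disjoint and contained in $B(0,1)$.

Generation zero consists of $B(0,t)$.  The children of a ball $B(c,r)$ are
the balls $B(c+ry_k,r/\Gamma)$.  Thus generation $j$ is a family
$\mathcal G_j$ of $\Gamma^{3j}$ disjoint balls of radius
$r_j=t\Gamma^{-j}$.  The doubles of the children of a ball are disjoint and
lie in that ball.  We stop at generation
\[
 h=\lfloor L/\log\Gamma\rfloor,
\]
so that $h\simeq L$, $t/r_h\leq\la$, and $r_h\geq\la^{-7}$.

Fix a probability density $\omega\in C_c^\infty(B(0,1))$.  Let $c_B$ denote
the center of $B$, and let $\nu$ be the periodic extension of
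\[
 \Gamma^{-3h}\sum_{B\in\mathcal G_h}r_h^{-4}\,
 \omega\Bigl(\frac{y-c_B}{r_h}\Bigr).
\]
Let $\varphi$ be the mean-zero solution of $\Delta\varphi=\nu-1$.  This
gives \eqref{eq:moment}.

Each ball in $\mathcal G_j$ carries mass $(r_j/t)^3$, and a ball of radius
at most $r_j$ meets a bounded number of them.  Moreover,
$\norm\nu_{L^\infty}\lesssim t^{-3}r_h^{-1}$.  Hence
\[
 \int_{B(y,r)}\nu\lesssim
 \min\Bigl\{1,\ \frac{r^3}{t^3},\ \frac{r^4}{t^3r_h}\Bigr\}
 \qquad(0<r\leq1).
\]
The gradient of the Green function of $\T^4$ is bounded by
$C\operatorname{dist}(y,\Z^4)^{-3}$.  It is integrable, which gives the
second bound in \eqref{eq:potential}.  For the first bound, split the
convolution with $\nu$ into dyadic annuli.  Each of the $O(L)$ radii between
$r_h$ and $t$ contributes $O(t^{-3})$.  The other radii contribute two
geometric series with sum $O(t^{-3})$.

For the third bound, take $p=1+1/L$.  The Calder\'on--Zygmund constant in
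$L^p$ is $O((p-1)^{-1})$ as $p\downarrow1$~\cite[Chapter~II]{Stein}.  Since
$\norm\nu_{L^1}=1$ and $\norm\nu_{L^\infty}\lesssim\la^{28}$,
\[
 \norm{\nabla^2\varphi}_{L^1}
 \lesssim L\norm{\nu-1}_{L^p}
 \lesssim L\bigl(1+\norm\nu_{L^\infty}^{1/L}\bigr)\lesssim L.
\]

To construct $V$, define $\beta\in(0,1)$ by $(1-\beta)^h=\kappa$.  Then
\[
 \beta h\leq\log(1/\kappa),\qquad\beta\lesssim_\kappa L^{-1}.
\]
Fix $\theta\in C_c^\infty(B(0,2))$ with $0\leq\theta\leq1$ and $\theta=1$ on
$B(0,1)$.  For $B\in\mathcal G_j$, put $\theta_B(y)=\theta((y-c_B)/r_j)$.
Define $V$ and $\sigma$ as the periodic extensions of
\begin{align*}
 V(y)&=\sum_{j=1}^h\beta(1-\beta)^{j-1}
 \sum_{B\in\mathcal G_j}\theta_B(y)\,(y-c_B),\\
 \sigma(y)&=\sum_{j=1}^h\beta(1-\beta)^{j-1}
 \sum_{B\in\mathcal G_j}\theta_B(y).
\end{align*}
Both sums are supported in $B(0,t)$, and
$\abs V\leq2\sum_{j\geq1}r_j\lesssim t$.  Also,
$0\leq\sigma\leq1-(1-\beta)^h=1-\kappa$, with equality on the right on the
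balls of $\mathcal G_h$.

The difference $DV-\sigma I$ consists of the terms containing
$\nabla\theta_B$.  These are supported in the annuli $2B\setminus B$.  The
annuli of all generations $1\leq j\leq h$ are pairwise disjoint, and they
do not meet $\supp\nu$.  On an annulus of generation $j$,
\[
 \abs{DV-\sigma I}\lesssim\beta,\qquad
 \abs{D^2V}\lesssim\beta r_j^{-1},\qquad
 \abs{D^3V}\lesssim\beta r_j^{-2}.
\]
These three quantities vanish off the annuli.  This proves
\eqref{eq:contraction}, and
\[
 \norm{D^2V}_{L^1}\lesssim\beta\sum_{j=1}^h\Gamma^{3j}r_j^3
 =\beta ht^3\lesssim_\kappa t^3.
\]
Finally, $\norm V_{C^3}\lesssim\la^{14}$ and
$\norm\varphi_{C^3}\lesssim\norm\nu_{C^2}\lesssim r_h^{-6}\leq\la^{42}$.
\end{proof}

\section{One-step estimates}

\subsection{Concentration and contraction}

Fix $\kappa\in(0,1/2)$ and an index $b=(a,j,l)$.  In this section $\la$ is
sufficiently large in terms of $\kappa$ and the fixed data, and
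$L=\log\la$.  Let $J$ be a smooth almost complex structure, let $v$ be a
smooth vector field supported in $\supp\psi_a$, and let $m>0$.  Assume that
\begin{equation}\label{eq:hypotheses}
 \begin{gathered}
 \norm{J-J_0}_{L^\infty}\leq\eps_0,\qquad
 \norm J_{C^2}\leq\la,\qquad\norm v_{C^1}\leq\la,\\
 \norm v_{L^1}\leq m,\qquad m\geq\la^{-1/2}.
 \end{gathered}
\end{equation}
We write $T=T_b[J,v]$.

Divide the coordinate space of $U_a$ into cubes $Q$ of side $\la^{-3}$ with
centers $x_Q$.  Put $a_Q=\abs{v(x_Q)}$, and call $Q$ active if
$a_Q\geq\la^{-1}$.  Active cubes lie in $U_a$.  By \eqref{eq:hypotheses},
\begin{equation}\label{eq:cube-sum}
 \sum_{Q\text{ active}}a_Q\abs Q\lesssim m,\qquad
 \abs T\lesssim\la^{-1}\quad\text{outside the active cubes}.
\end{equation}
We modify $J$ only in the interiors of the active cubes.

Fix an active cube $Q$.  The forms $\alpha_1^J,\ldots,\alpha_n^J$ at $x_Q$
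define affine coordinates $z\in\C^n$ centered at $x_Q$.  This change of
coordinates is uniformly bi-Lipschitz.  Order the coordinates so that $z_1$
and $z_2$ correspond to $\alpha_j^J$ and $\alpha_l^J$.  Then
\[
 J(x_Q)=i,\qquad T_Q:=T(x_Q)=\overline{dz_1\wedge dz_2}\;v_Q,
 \qquad v_Q=v(x_Q).
\]
On $Q$ we have
\begin{equation}\label{eq:freezing}
 \abs{J-i}\lesssim\la^{-2},\qquad\abs{T-T_Q}\lesssim\la^{-1}.
\end{equation}
Let $Q^\circ$ be the set of points of $Q$ at distance greater than
$\la^{-4}$ from $\partial Q$.  Choose
$\chi\in C_c^\infty(\operatorname{int}Q)$ with $0\leq\chi\leq1$, $\chi=1$ on
$Q^\circ$, and $\abs{\nabla^k\chi}\lesssim\la^{4k}$ for $k\leq3$.

Set
\begin{equation}\label{eq:scales}
 s=\la^{-16},\qquad t=(a_QsL^3)^{1/3}.
\end{equation}
Since $\la^{-1}\leq a_Q\leq\la$, we have $\la^{-6}\leq t\leq\la^{-4}$.  Take
$\nu,\varphi,\sigma,V$ from Lemma~\ref{lem:profile}, and put
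$\nu_s(z)=\nu(z'/s)$.  Covering by the cells of the lattice $s\Z^{2n}$
shows that, for $f\geq0$ on $\T^4$,
\begin{equation}\label{eq:averaging}
 \int_Qf(z'/s)\lesssim\abs Q\int_{\T^4}f,\qquad
 \int_{Q\setminus Q^\circ}f(z'/s)\lesssim\la^{-1}\abs Q\int_{\T^4}f.
\end{equation}

Let $S_0$ be the matrix field of Lemma~\ref{lem:linear} for
$\phi(z')=s^2\varphi(z'/s)$ and the vector $v_Q$, and let $S=\chi S_0$.  By
\eqref{eq:potential}, \eqref{eq:scales}, and \eqref{eq:averaging},
\begin{equation}\label{eq:S-bounds}
 \begin{gathered}
 \norm{S_0}_{L^\infty}\lesssim a_QsLt^{-3}=L^{-2},\qquad
 \int_Q\abs{S_0}\lesssim\la^{-16}a_Q\abs Q,\\
 \int_Q\abs{\nabla S}\lesssim La_Q\abs Q.
 \end{gathered}
\end{equation}
The concentrated structure is
\begin{equation*}
 \widetilde J=(I+S)J(I+S)^{-1}.
\end{equation*}

Regard $V$ as taking values in $\C^2\times\{0\}\subset\C^n$, and define
\begin{equation*}
 \Phi(z)=z-s\chi(z)V(z'/s).
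\end{equation*}
For $\tau>0$, let $D_\tau$ be the complex-linear map that multiplies
$z_1,z_2$ by $\tau$ and fixes the other coordinates.  Since
$s\abs V\abs{\nabla\chi}\lesssim\la^{-16}$, \eqref{eq:contraction} gives
\begin{equation}\label{eq:DPhi}
 \begin{gathered}
 \abs{D\Phi-D_\tau}\lesssim_\kappa L^{-1},\qquad
 \tau=1-\chi\,\sigma(z'/s)\in[\kappa,1],\\
 D\Phi=D_\kappa\quad\text{on }Q^\circ\cap\supp\nu_s.
 \end{gathered}
\end{equation}
In particular, the symmetric part of $D\Phi$ is at least $\kappa/2$ on all
of $\C^n$.  Thus $\Phi$ is an injective local diffeomorphism.  It equals the
identity outside a compact subset of $\operatorname{int}Q$, so it is a
diffeomorphism of $\C^n$ preserving $Q$.  Its bi-Lipschitz constant is at
most $C_\kappa$.

Put
\[
 Z_Q=\bigl\{z\in Q:z'/s\in\overline{B(0,t)}+\Z^4\bigr\}.
\]
The map $\Phi$ is the identity off $Z_Q$, and $\nu_s=0$ on
$Q\setminus Z_Q$.  By bijectivity and \eqref{eq:averaging},
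\begin{equation}\label{eq:Z}
 \Phi(Z_Q)=Z_Q,\qquad\abs{Z_Q}\lesssim t^4\abs Q\leq\la^{-16}\abs Q.
\end{equation}

On each active cube define $J^+=\Phi_*\widetilde J$, that is,
\begin{equation}\label{eq:update}
 J^+\circ\Phi=D\Phi\,\widetilde J\,(D\Phi)^{-1},
\end{equation}
and put $J^+=J$ elsewhere.  This is a smooth almost complex structure on
$M$.  We set
\[
 \cE=N_{J^+}-N_J+T,\qquad Z=\bigcup_{Q\text{ active}}Z_Q.
\]

\subsection{Error estimates}

On an active cube, define $E$ by
\begin{equation}\label{eq:N-tilde}
 N_{\widetilde J}=(N_J-T)+\chi\nu_sT_Q+E.
\end{equation}

\subsubsection*{Nonlinear and freezing errors}

Differentiating $\widetilde J$ gives
\[
 \nabla\widetilde J=\nabla J+[\nabla S,J]
 +O\bigl(\abs S(\abs{\nabla S}+\abs{\nabla J})\bigr),
 \qquad\abs{\widetilde J-J}\lesssim\abs S.
\]
Since $\cB(K,W)$ is bilinear in $K$ and $\nabla W$,
\[
 N_{\widetilde J}=N_J+\cB(i,[S,i])
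 +O\bigl((\abs S+\abs{J-i})\abs{\nabla S}+\abs S\abs{\nabla J}\bigr).
\]
Lemma~\ref{lem:linear} and \eqref{eq:moment} give
\[
 \cB(i,[S,i])=\chi(\nu_s-1)T_Q+O\bigl(\abs{\nabla\chi}\abs{S_0}\bigr).
\]
Using \eqref{eq:freezing} and \eqref{eq:S-bounds}, we obtain
\[
 \abs E\lesssim L^{-2}\abs{\nabla S}+\la^4\abs{S_0}+\abs{T-\chi T_Q}.
\]
The last term has integral $O(\la^{-1}(1+a_Q)\abs Q)$.  Hence
\begin{equation}\label{eq:E-bound}
 \int_Q\abs E\lesssim(L^{-1}a_Q+\la^{-1})\abs Q.
\end{equation}
On $Q\setminus Z_Q$ we have $J^+=\widetilde J$ and $\nu_s=0$, so $\cE=E$.
Outside the active cubes, $\cE=T$.  Equations \eqref{eq:cube-sum} and
\eqref{eq:E-bound}, together with $m\geq\la^{-1/2}$, yield
\begin{equation}\label{eq:error-outside}
 \norm\cE_{L^1(M\setminus Z)}\lesssim L^{-1}m.
\end{equation}

\subsubsection*{Concentrated error}

By naturality, $N_{J^+}=\Phi_*N_{\widetilde J}$.  Changing variables and
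using \eqref{eq:Z},
\[
 \int_{Z_Q}\abs{N_{J^+}}\lesssim\int_{Z_Q}\varrho\,\abs{N_{\widetilde J}},
 \qquad
 \varrho=\abs{D\Phi}\,\abs{(D\Phi)^{-1}}^2\,\abs{\det D\Phi}.
\]
We have $\varrho\lesssim_\kappa1$ everywhere.  On $Q^\circ\cap\supp\nu_s$,
\eqref{eq:DPhi} gives $\varrho\lesssim\kappa^{-2}\kappa^4=\kappa^2$, with a
constant independent of $\kappa$.  Therefore \eqref{eq:moment} and
\eqref{eq:averaging} imply
\[
 \int_Q\varrho\,\chi\nu_s\abs{T_Q}
 \leq(C\kappa^2+C_\kappa\la^{-1})\,a_Q\abs Q.
\]
Since $\abs{N_J}+\abs T\lesssim\la$, \eqref{eq:Z} gives
\[
 \int_{Z_Q}\abs{N_J-T}\lesssim\la^{-15}\abs Q.
\]
Insert these two bounds and \eqref{eq:E-bound} into \eqref{eq:N-tilde}, and
sum over the active cubes.  The result is
\begin{equation}\label{eq:error-inside}
 \norm\cE_{L^1(Z)}\leq(C\kappa^2+C_\kappa L^{-1})\,m.
\end{equation}

\subsection{Size of the increment}

On an active cube, $\widetilde J=i+O(L^{-2})$.  The map $D_\tau$ commutes
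with $i$.  Hence \eqref{eq:DPhi} and \eqref{eq:update} give
$\abs{J^+-i}\lesssim_\kappa L^{-1}$ on $Q$.  With \eqref{eq:freezing}, this
proves
\begin{equation}\label{eq:increment-sup}
 \norm{J^+-J}_{L^\infty}\lesssim_\kappa L^{-1}.
\end{equation}
In particular, this norm is at most one.  Off $Z_Q$ we have
$\abs{J^+-J}\lesssim\abs S$.  Thus \eqref{eq:S-bounds} and \eqref{eq:Z} give
\begin{equation}\label{eq:increment-L2}
 \norm{J^+-J}_{L^1}\lesssim\la^{-15},\qquad
 \norm{J^+-J}_{L^2}\leq\la^{-7}.
\end{equation}

For the first derivatives, note that
\[
 \abs{D^2\Phi}\lesssim s^{-1}\abs{D^2V(z'/s)}+\la^4\mathbf 1_{Z_Q}.
\]
By \eqref{eq:profile-size}, \eqref{eq:scales}, and \eqref{eq:averaging},
\[
 \int_Q\abs{D^2\Phi}\lesssim_\kappa(s^{-1}t^3+\la^{-12})\abs Q
 =(L^3a_Q+\la^{-12})\abs Q.
\]
Differentiating \eqref{eq:update} and changing variables, we obtain
\begin{align*}
 \int_Q\abs{\nabla J^+-\nabla J}
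 &\lesssim_\kappa\int_Q\bigl(\abs{\nabla S}+\la\abs S\bigr)
 +\int_{Z_Q}\bigl(\la+\abs{D^2\Phi}\bigr)\\
 &\lesssim_\kappa(L^3a_Q+\la^{-12})\abs Q.
\end{align*}
Consequently,
\begin{equation}\label{eq:increment-W11}
 \norm{J^+-J}_{W^{1,1}}\lesssim_\kappa L^3m.
\end{equation}

Finally, \eqref{eq:profile-size} bounds $\norm S_{C^2}$ and
$\norm{D\Phi}_{C^2}$ by $\la^{100}$, and
$\abs{(D\Phi)^{-1}}\leq C_\kappa\leq\la$.  The chain rule in
\eqref{eq:update} therefore gives
\begin{equation}\label{eq:increment-C2}
 \norm{J^+}_{C^2}\leq\la^A
\end{equation}
for an absolute constant $A\geq1$.

\subsection{The iteration step}

Estimates \eqref{eq:Z} and
\eqref{eq:error-outside}--\eqref{eq:increment-C2} prove the following
statement.

\begin{proposition}\label{prop:step}
There are constants $A,C\geq1$ with the following property.  For every
$\kappa\in(0,1/2)$ there are $C_\kappa$ and $\la_*(\kappa)$ such that, if
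$\la\geq\la_*(\kappa)$, $L=\log\la$, and $J,v,m$ satisfy
\eqref{eq:hypotheses} for an index $b$, then there are a smooth almost
complex structure $J^+$ and a set $Z\subset M$ with $\abs Z\leq\la^{-1}$
such that
\begin{gather*}
 \norm{J^+-J}_{L^\infty}\leq C_\kappa L^{-1},\qquad
 \norm{J^+-J}_{L^2}\leq\la^{-7},\\
 \norm{J^+-J}_{W^{1,1}}\leq C_\kappa L^3m,\qquad
 \norm{J^+}_{C^2}\leq\la^A.
\end{gather*}
Moreover, $\cE=N_{J^+}-N_J+T_b[J,v]$ satisfies
\begin{equation*}
 \norm\cE_{L^1(M)}\leq(C\kappa^2+C_\kappa L^{-1})m,\qquad
 \norm\cE_{L^1(M\setminus Z)}\leq CL^{-1}m.
\end{equation*}
\end{proposition}

\section{Iteration}

A stage consists of $b_*$ steps, one for each term in
\eqref{eq:decomposition}.  At the end of a stage we deliberately leave a
small prescribed error.  These errors tend to zero, but they will exclude
holomorphic functions in the limit.

For a large $\la_0$, set
\[
 \la_{k+1}=\la_k^{3A},\qquad L_k=\log\la_k=(3A)^kL_0.
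\]
With $\kappa,\vartheta\in(0,1/2)$ to be chosen, put
\[
 m_q=\vartheta^q\bigl(1+\norm{N_{J_0}}_{L^1}\bigr),\qquad
 \eta_q=\kappa m_q.
\]
Let $(a_q,r_q)_{q\geq0}$ run periodically through all pairs consisting of a
chart index $a$ and an integer $1\leq r\leq n$.

\subsection{The induction}

\begin{proposition}\label{prop:induction}
There are $\kappa,\vartheta\in(0,1/2)$ with
$\vartheta(3A)^{3b_*}\leq1/2$ such that the following holds for every
sufficiently large $\la_0$.  There is a sequence of smooth almost complex
structures $J^{(k)}$ with $J^{(0)}=J_0$ and the properties below.  We write
\[
 w_k=J^{(k+1)}-J^{(k)},\qquad J_q=J^{(qb_*)},\qquad
 P_q=T_{(a_q,1,2)}[J_q,\psi_{a_q}e_{r_q}].
\]
\begin{enumerate}[label=\textup{(\roman*)}]
 \item $\norm{J^{(k)}-J_0}_{L^\infty}\leq\eps_0$ and
 $\norm{J^{(k)}}_{C^2}\leq\la_k^{1/3}$.
 \item For $qb_*\leq k<(q+1)b_*$,
 \[
  \norm{w_k}_{L^\infty}\lesssim_\kappa L_k^{-1},\qquad
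  \norm{w_k}_{L^2}\leq\la_k^{-7},\qquad
  \norm{w_k}_{W^{1,1}}\lesssim_\kappa L_k^3m_q.
 \]
 \item $\norm{N_{J_q}}_{L^1}\leq m_q$ and $\eta_q\geq\la_{qb_*}^{-1}$.
 \item $\eta_q^{-1}N_{J_{q+1}}-P_q\to0$ in measure as $q\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\la_0\geq\vartheta^{-2}+\kappa^{-2}$, then
$m_q\geq\la_{qb_*}^{-1/2}$ and $\eta_q\geq\la_{qb_*}^{-1}$ for every $q$.
For large $\la_0$, the structure $J_0$ satisfies (i) and (iii).

Suppose that $J_q$ has been constructed.  For $b=(a,j,l)$, put
\[
 v_b=\psi_aN_{J_q}(e_j,e_l)-
 \begin{cases}
  \eta_q\psi_ae_{r_q},&b=(a_q,1,2),\\
  0,&\text{otherwise}.
 \end{cases}
\]
By \eqref{eq:decomposition},
\begin{equation}\label{eq:stage-sum}
 \sum_bT_b[J_q,v_b]=N_{J_q}-\eta_qP_q.
\end{equation}
There is $C_1\geq1$, independent of $\kappa$, such that
$\norm{v_b}_{L^1}\leq C_1m_q$.  Also,
\[
 \norm{v_b}_{C^1}\lesssim\la_{qb_*}^{2/3}+m_0,
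\]
so $\norm{v_b}_{C^1}\leq\la_{qb_*}$ when $\la_0$ is large.

Enumerate the indices $b$ as $b(k)$, $qb_*\leq k<(q+1)b_*$.  For these $k$
in succession, apply Proposition~\ref{prop:step} with
\[
 J=J^{(k)},\qquad v=v_{b(k)},\qquad\la=\la_k,\qquad m=C_1m_q.
\]
Denote the resulting structure, error, and set by $J^{(k+1)}$, $\cE_k$, and
$Z_k$.  This gives (ii).  Since $\la_k^A=\la_{k+1}^{1/3}$ and
$\sum_kL_k^{-1}\leq2L_0^{-1}$, property (i) is preserved when $\la_0$ is
large.  In particular, the hypotheses \eqref{eq:hypotheses} hold at each
step.

Adding the identities that define the $\cE_k$ and using
\eqref{eq:stage-sum}, we obtain
\begin{equation}\label{eq:stage-error}
 N_{J_{q+1}}-\eta_qP_q=\sum_k\cE_k
 +\sum_k\bigl(T_{b(k)}[J_q,v_{b(k)}]-T_{b(k)}[J^{(k)},v_{b(k)}]\bigr),
\end{equation}
where $k$ ranges over the current stage.  By \eqref{eq:T-Lipschitz} and
(ii), the second sum has $L^1$ norm at most $C_\kappa L_{qb_*}^{-1}m_q$.
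Since $\norm{\eta_qP_q}_{L^1}\lesssim\kappa m_q$,
\[
 \norm{N_{J_{q+1}}}_{L^1}\leq(C_2\kappa+C_\kappa L_0^{-1})m_q,
\]
with $C_2$ independent of $\kappa$, $\vartheta$, and $\la_0$.

We now fix the constants.  Put $\vartheta=(C_2+1)\kappa$, and choose
$\kappa$ so small that $\vartheta(3A)^{3b_*}\leq1/2$.  This is possible
because $A$, $b_*$, and $C_2$ do not depend on $\kappa$.  Then take $\la_0$
so large that the preceding requirements hold, $\la_0\geq\la_*(\kappa)$, and
$C_\kappa L_0^{-1}\leq\kappa$.  This proves (iii) at index $q+1$.

The union of the sets $Z_k$ in stage $q$ has measure at most
$b_*\la_{qb_*}^{-1}$.  On its complement, the right side of
\eqref{eq:stage-error} has $L^1$ norm at most $C_\kappa L_{qb_*}^{-1}m_q$.
Dividing by $\eta_q=\kappa m_q$ gives (iv).
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
Take the sequence from Proposition~\ref{prop:induction}.  It converges
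uniformly to a continuous almost complex structure $J$, and
\begin{equation}\label{eq:tails}
 \norm{J-J^{(k)}}_{L^\infty}\lesssim_\kappa L_k^{-1},\qquad
 \norm{J-J^{(k)}}_{L^2}\leq2\la_k^{-7}.
\end{equation}
Choose $\la_0$ so large that $\norm{J-J_0}_{L^\infty}<\eps$.  In the rest of
the proof, constants may depend on $\kappa$ and $\la_0$.

For $k$ in stage $q$,
\begin{equation}\label{eq:summable}
 \norm{w_k}_{W^{1,1}}\lesssim(3A)^{3b_*q}\vartheta^q\leq2^{-q}.
\end{equation}
Thus $J_q\to J$ in $C^0\cap W^{1,1}$, and $N_{J_q}\to N_J$ in $L^1$.  Since
$\norm{N_{J_q}}_{L^1}\leq m_q\to0$, we have $N_J=0$ almost everywhere.  This
proves (i).

For $w=\psi_aw_k$, written in the chart $U_a$,
\[
 \int\abs{w(x+y)-w(x)}^2\,dx
 \lesssim\abs y\,\norm{w_k}_{W^{1,1}}
 \min\{L_k^{-1},\la_{k+1}\abs y\}.
\]
Integrate this bound against $\abs y^{-2n-1}\,dy$ over $\abs y<1$, splitting
at $\abs y=\la_{k+1}^{-1}$.  It follows that
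\[
 \norm{w_k}_{H^{1/2}}^2
 \lesssim(1+L_{k+1}L_k^{-1})\norm{w_k}_{W^{1,1}}
 \lesssim\norm{w_k}_{W^{1,1}}.
\]
By \eqref{eq:summable}, $J\in H^{1/2}$.

For small $r$, choose $k$ with $\la_k\leq r^{-1}<\la_{k+1}$.  If
$\abs{x-x'}\leq r$ in a chart, then \eqref{eq:tails} gives
\[
 \abs{J(x)-J(x')}\lesssim\la_k^{1/3}r+L_k^{-1}
 \lesssim\frac1{\abs{\log r}}.
\]
This proves (ii).

To prove (iii), let $F$ be $J$-holomorphic on an open set $U$.  Fix a pair
$(a,r)$ and a function $\xi\in C_c^\infty(U\cap U_a)$.  Let $q\to\infty$
through the indices with $(a_q,r_q)=(a,r)$.  Put
\[
 \Lambda=\la_{(q+1)b_*},\qquad
 G_q=\eta_q^{-1}N_{J_{q+1}},\qquad
 \zeta_q=\bigl(1-\abs{G_q-P_q}\bigr)_+.
\]
Parts (i) and (iii) of Proposition~\ref{prop:induction} give
$\eta_q^{-1}\leq\Lambda$ and
$\norm{\nabla\zeta_q}_{L^\infty}\lesssim\Lambda^2$.  Apply
Lemma~\ref{lem:holomorphic} with $K=J_{q+1}$ and $\zeta=\xi\zeta_q$.  By
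\eqref{eq:tails},
\begin{equation}\label{eq:test}
 \abs{\int\xi\zeta_q\,dF\bigl(G_q(e_1,e_2)\bigr)}
 \lesssim_{F,\xi}\Lambda\cdot\Lambda^{-7}\cdot\Lambda^2
 \longrightarrow0.
\end{equation}
On the other hand, $P_q(e_1,e_2)=\psi_ae_r$.  The fields
$\zeta_qG_q(e_1,e_2)$ are uniformly bounded by the definition of $\zeta_q$.
They converge in measure to $\psi_ae_r$ by
Proposition~\ref{prop:induction}(iv).  Dominated convergence and
\eqref{eq:test} yield
\[
 \int\xi\psi_a\,dF(e_r)=0.
\]
Hence $\psi_a\,dF(e_r)=0$ almost everywhere in $U$, for all $a$ and $r$.
Since $dF(Je_r)=i\,dF(e_r)$ and the vectors $e_r,Je_r$ span the tangent
space, $dF=0$ almost everywhere.
\end{proof}

\appendix

\section{\texorpdfstring{Rigidity for $p>1$}{Rigidity for p>1}}

We use the following standard facts about systems with continuous
coefficients.  The unknown $u$ may be vector-valued, and $\mathcal A(x)$
acts linearly on its gradient.

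\begin{lemma}\label{lem:elliptic}
Let $\mathcal A$ be continuous on $\T^{2n}$, with operator norm at most
$1/2$ at each point, and consider
\begin{equation}\label{eq:elliptic}
 \Delta u=\dv(\mathcal A\nabla u+g).
\end{equation}
\begin{enumerate}[label=\textup{(\roman*)}]
 \item If $1<p<\infty$ and $g\in L^p(\T^{2n})$, there is exactly one
 mean-zero solution $u\in W^{1,p}(\T^{2n})$, and
 $\norm{\nabla u}_{L^p}\leq C_{p,\mathcal A}\norm g_{L^p}$.  For $p=2$ the
 constant may be taken to be $2$.
 \item Let $B'\Subset B$ be balls.  If $g\in L^\infty(B)$ and
 $u\in W^{1,p}(B)\cap L^2(B)$ solves \eqref{eq:elliptic} in $B$ for some
 $p>1$, then
 \[
  \norm{\nabla u}_{L^2(B')}
  \leq C_{B,B'}\bigl(\norm u_{L^2(B)}+\norm g_{L^2(B)}\bigr).
 \]
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\leq\tau\leq1$, consider $\Delta-\dv(\tau\mathcal A\nabla)$ as a map
between the mean-zero subspaces of $W^{1,p}$ and $W^{-1,p}$.  Freezing the
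coefficients and applying the Mikhlin theorem shows that it is bounded
below modulo a compact operator.  It is therefore semi-Fredholm, and its
index is zero by continuity in $\tau$.  For $p\geq2$, the energy estimate
gives injectivity and hence invertibility.  Duality gives the case $p<2$.
The energy estimate also gives the constant for $p=2$.

For (ii), suppose that $p<2$, and put $p^*=2np/(2n-p)$.  If
$\zeta\in C_c^\infty(B)$, then $\zeta u$ solves an equation of the form
\eqref{eq:elliptic} on $\T^{2n}$, with an additional mean-zero source in
$L^p$.  This source is the divergence of a field in
$W^{1,p}\subset L^{p^*}$, and the other new terms in $g$ also lie in
$L^{p^*}$.  By existence and uniqueness in (i), $\zeta u\in W^{1,p^*}$.
After finitely many repetitions, $u\in W^{1,2}_{\mathrm{loc}}(B)$.  Testing
with $\zeta^2u$ then gives the estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
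Fix a point of $M$ and coordinates centered there with $J(0)=i$.  After a
dilation, $J$ and all $J_k$ with large $k$ are as close to $i$ as we wish on
$B(0,1/2)$.  Their $(-i)$-eigenspaces are spanned by
\[
 X_j=\partial_{\bar j}+\sum_r\mu_j^r\partial_r,\qquad
 X_{k,j}=\partial_{\bar j}+\sum_r\mu_{k,j}^r\partial_r
 \qquad(1\leq j\leq n).
\]
Here $\mu$ is smooth, $\mu_k\in C^0\cap W^{1,p_k}$, the coefficients are
small, and $\mu_k\to\mu$ uniformly.  The bracket $[X_j,X_l]$ has components
only along the $\partial_r$.  Thus $N_J=0$ at a point if and only if all
these brackets vanish there.  The same algebraic fact gives
$[X_{k,j},X_{k,l}]=0$ almost everywhere.

Multiply $\mu$ and $\mu_k$ by a cutoff supported in $B(0,1/2)$ and equal to
one on $B=B(0,1/4)$, and extend them periodically.  Fix $r_0$, and let $F$
be a smooth periodic function equal to $z_{r_0}$ on $B$.  Put
$H=\sum_j\partial_jX_jF$.  We seek $F_k=F+f_k$ with
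$\sum_j\partial_jX_{k,j}F_k=H$, or equivalently
\[
 \frac14\Delta f_k=-\sum_{j,r}\partial_j\bigl(
 \mu_{k,j}^r\partial_rf_k+(\mu_{k,j}^r-\mu_j^r)\partial_rF\bigr).
\]
Lemma~\ref{lem:elliptic}(i) gives a solution with $\nabla f_k\in L^q$ for
every $q<\infty$, and
\[
 \norm{\nabla f_k}_{L^2}\lesssim\norm{\mu_k-\mu}_{L^\infty}
 \longrightarrow0.
\]
Fix $1<p<p_k$.  The difference quotients of $f_k$ solve the same system
with data bounded in $L^p$, because $\nabla\mu_k\in L^{p_k}$ and
$\nabla f_k\in L^q$ for every finite $q$.  Hence $f_k\in W^{2,p}$.

It follows that $u_{k,j}=X_{k,j}F_k$ belongs to $W^{1,p}$ and converges to
$X_jF$ in $L^2$.  The product rule gives
\begin{equation}\label{eq:closed}
 X_{k,j}u_{k,l}-X_{k,l}u_{k,j}=[X_{k,j},X_{k,l}]F_k=0
 \qquad\text{a.e. in }B.
\end{equation}
Together with $\sum_j\partial_ju_{k,j}=H$, this implies that, in $B$,
\begin{align*}
 \frac14\Delta u_{k,l}
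 &=\sum_j\partial_j\bigl(\partial_{\bar j}u_{k,l}
 -\partial_{\bar l}u_{k,j}\bigr)+\partial_{\bar l}H\\
 &=\sum_{j,r}\partial_j\bigl(\mu_{k,l}^r\partial_ru_{k,j}
 -\mu_{k,j}^r\partial_ru_{k,l}\bigr)+\partial_{\bar l}H.
\end{align*}
By Lemma~\ref{lem:elliptic}(ii), the functions $u_{k,j}$ are bounded in
$W^{1,2}(B(0,1/8))$, uniformly in $k$.  They therefore converge weakly in
that space to $X_jF$.

Since $\mu_k\to\mu$ uniformly, we may pass to the limit in
\eqref{eq:closed}.  We obtain $[X_j,X_l]z_{r_0}=0$ on $B(0,1/8)$.  As $r_0$
is arbitrary, all the brackets vanish there.  The initial point was also
arbitrary, so $N_J=0$ on $M$.
\end{proof}

\end{document}
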